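\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title{On the Diophantine equation $x^2+y^{2n}=z^m$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Diophantine equations, generalized Fermat equation, modular curves}
\subjclass[2020]{Primary 11D41; Secondary 11D61, 11G18}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}
\maketitle

\section{Introduction}
Several authors have investigated the equation
$$
x^2+q^{2n}=Bz^m,
$$
where $q$ is a prime; see e.g.\ Le \cite{Le} and B\'erczes and Pink \cite{BP} for $B=1$, and Tengely \cite{Te} for $B=2$. A factorization in $\Z[i]$ writes $q^n$ as a value of a binary form which splits over a real cyclotomic field, and one then exploits the primality of $q$. If $B=1$ and $q$ is replaced by an arbitrary integer, we get the generalized Fermat equation $x^2+y^{2n}=z^m$. For fixed $n\geq2$ and $m\geq5$ it has finitely many coprime solutions by Darmon and Granville \cite{DG}. The Fermat--Catalan conjecture predicts finiteness even when the exponents vary. Bennett, Ellenberg and Ng \cite{BEN} solved the equation for $n=2$, and Bennett and Chen \cite{BC} for $n=3$. For unknown $n$, Bennett, Chen, Dahmen and Yazdani \cite{BCDY} settled $m=9,10,15$, and Michaud-Jacobs \cite{MJ} treated $m=3r$ for each prime $r$ and all large primes $n$. Dahmen \cite{Da} and Chen \cite{Ch5} dealt with $m=3$ and $m=5$, respectively, for primes $n$ in certain residue classes. Anni and Siksek \cite{AS} studied the primes $m\leq13$ when $x$ is a perfect power as well. None of these results gives finiteness in $(x,y,z,n)$ for a prime $m$. One obstacle is the solution $(0,1,1)$, which survives level lowering. Another is that the spaces of Hilbert modular forms involved grow rapidly with $m$.

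Here we prove finiteness in $(x,y,z,n)$ for a positive proportion of the primes $m$, and hence for almost all integers $m$. This is Theorem \ref{main}. Theorem \ref{cases} concerns an arbitrary prime $m\geq5$ and removes the obstruction coming from $(0,1,1)$. It depends on Theorem \ref{cartan}, an analogue over number fields of any degree of the theorem of Darmon and Merel \cite{DM} on Cartan subgroups. No modular forms have to be computed.

Our Frey curves are of the types used in \cite{AS}, \cite{Da} and \cite{MJ}. As in the recent work of Freitas \cite{Fr} and of Billerey, Chen, Dieulefait and Freitas \cite{BCDF}, we use that congruences between traces become equalities for large exponents. Our use of quadratic reciprocity is in the spirit of Terjanian \cite{Ter}. The proof of Theorem \ref{cartan} follows Mazur's method, as developed by Momose \cite{Mo}, Kamienny \cite{Kam} and Merel \cite{Me}; for Borel subgroups see Najman and Turcas \cite{NT}. The new step there is an independence result at several cusps of a non-split Cartan curve, uniform in the characteristic.

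\section{A finiteness result}
We call a solution in integers of
\begin{equation}\label{eq}
x^2+y^{2n}=z^m
\end{equation}
\emph{proper} if $xyz\neq0$ and $\gcd(x,y)=1$. For $m\geq2$, Lebesgue's theorem \cite{Leb} shows that a proper solution has $|y|>1$.

\begin{thm}\label{main}
Suppose that the positive integer $m$ is divisible by
\begin{itemize}
\item a prime $r\equiv13$ or $37\pmod{40}$, or
\item two distinct primes $r,r'\geq5$ such that $2$ has even order modulo $r$.
\end{itemize}
Then \eqref{eq} has only finitely many proper solutions $(x,y,z,n)$ with $n\geq2$. In particular it has none when $n$ is large in terms of $m$.
\end{thm}

\begin{rem}
The first condition holds for one eighth of the primes, and therefore for a set of integers $m$ of density one. We are not able to treat every prime $m$, and our bounds are not effective. Nor do we obtain an analogue for $x^2+y^{2n}=2z^m$: there the solution $(1,1,1)$ does not lead to the $j$-invariant $1728$, on which Section 5 relies.
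\end{rem}

Let $r\geq5$ be a prime, and put $d=(r-1)/2$, $\zeta=e^{2\pi i/r}$ and
$$
\theta_j=\zeta^j+\zeta^{-j},\qquad \tau_j=\tan^2\frac{\pi j}{r}=\frac{2-\theta_j}{2+\theta_j},\qquad \tau=\tau_1,\qquad K=\Q(\theta_1).
$$
For $\xi\in K$ and $r\nmid j$, we write $\xi_j$ for the image of $\xi$ under $\theta_1\mapsto\theta_j$. Let $\fr$ be the prime of $K$ above $r$. The numbers $2+\theta_j$ and $1+\theta_j$ are units, and
$$
(\tau)=\fr,\qquad N_{K/\Q}\tau=r,\qquad \tau\equiv-1\pmod4,\qquad(\tau_j-\tau_k)=4\fr
$$
for $1\leq j<k\leq d$. We have $K(\sqrt{-\tau})=\Q(\zeta)$, while $L=K(\sqrt\tau)$ is the maximal real subfield of $\Q(\zeta,i)$. A prime $\fl\nmid2r$ of $K$ is called \emph{inert} if it is inert in $L$. Since $L/\Q$ is abelian, the conjugates of an inert prime are inert. We shall need the following condition on $r$.
\begin{itemize}
\item[$(*)$] There are a subfield $K'\subseteq K$ of odd narrow class number and a prime $\ell\nmid2r$ such that the primes of $K$ above $\ell$ are inert, and for no $t\in\Z$ is $N_{K/K'}(t^2-1/\tau)$ a non-zero square modulo all primes of $K'$ above $\ell$.
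\end{itemize}

\begin{thm}\label{cases}
Let $r\geq5$ be a prime. If the prime $p$ is large in terms of $r$, then every proper solution of
\begin{equation}\label{eqp}
x^2+y^{2p}=z^r
\end{equation}
has the following properties.
\begin{itemize}
\item[(a)] $2\mid y$ or $r\mid y$.
\item[(b)] If $2$ has even order modulo $r$, then $r\mid y$.
\item[(c)] If $(*)$ holds, then $r\nmid y$.
\end{itemize}
\end{thm}

Theorem \ref{cases} is proved in Sections 3 and 5. The rest of this section sets up the proof and deduces Theorem \ref{main}. We start from the identity
\begin{equation}\label{fac}
\Im(u+iv)^r=rv\prod_{j=1}^d\Bigl(u^2-\frac{v^2}{\tau_j}\Bigr)=(-1)^dv\prod_{j=1}^df_j,\qquad f_j=v^2-\tau_ju^2.
\end{equation}

\begin{lem}\label{star}
Condition $(*)$ holds if there is a prime $\ell\equiv1\pmod4$ with $\ell-1\mid r-1$ and $\leg r\ell=-1$.
\end{lem}
\begin{proof}
Take $K'=\Q$. The norm of $\tau$ is a non-residue modulo $\ell$, so the primes above $\ell$ are inert. The field $\F_\ell$ contains $\sqrt{-1}$, and $a^r=a$ for all $a\in\F_\ell$. Hence $rN_{K/\Q}(t^2-1/\tau)=\Im(t+i)^r\equiv1\pmod\ell$ for every $t$, and the norm is a non-residue.
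\end{proof}

In a proper solution of \eqref{eqp} the number $z$ is odd. So $x+iy^p=(u+iv)^r$ with non-zero coprime integers $u,v$ of opposite parity, and $y^p$ is given by \eqref{fac}. The $f_j$ are prime to $2$, and $v,f_1,\ldots,f_d$ are pairwise coprime away from $\fr$. Thus their valuations at primes other than $\fr$ are divisible by $p$. Moreover, $2\mid y$ if and only if $2\mid v$, and $r\mid y$ if and only if $r\mid v$. In the latter case $\ord_\fr f_j=1$, whence $\ord_rv\equiv-1\pmod p$.

Given $U$ and $V\neq0$, put $s=U/V$ and $\eta=1-\tau s^2$. The curve
$$
W_{U,V}:\quad Y^2=X^3+2\tau UX^2+\tau V^2X
$$
has invariants
\begin{equation}\label{inv}
\Delta=-64\tau^3V^6\eta,\qquad j=\frac{64(4\eta-1)^3}{\eta}.
\end{equation}
We attach to a solution the curve $E=W_{u,v}$, of discriminant $-64\tau^3v^4f_1$. If $r\nmid y$, we also use, for $1\leq j<k\leq d$, the curves
$$
E_{jk}:\quad Y^2=X(X-A)(X+B),
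$$
where
\begin{equation}\label{ABC}
A=\frac{\tau_k}{\tau}f_j,\qquad B=-\frac{\tau_j}{\tau}f_k,\qquad C=-A-B=\frac{\tau_j-\tau_k}{\tau}v^2.
\end{equation}
The $E_{jk}$ have good reduction at $\fr$. At each prime not dividing $2r$, all these curves are semistable and the valuation of the minimal discriminant is divisible by $p$.

The next lemma collects \cite[Theorem 5]{FLS} and \cite[Theorems 6, 7 and 8]{FS}. By a newform over $K$ we mean a Hilbert newform of parallel weight $2$ and trivial character.

\begin{lem}\label{quoted}
\textup{(i)} Elliptic curves over $K$ are modular, apart from finitely many $j$-invariants.

\textup{(ii)} Let $p$ be large in terms of $K$. Let $W/K$ be a modular elliptic curve which, at each prime above $p$, is semistable with $p\mid\ord\Delta_{\min}$. Then $W[p]$ is irreducible and arises from a newform. Its level is the conductor of $W$ with those multiplicative primes removed at which $p\mid\ord\Delta_{\min}$.

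\textup{(iii)} A newform with rational eigenvalues which lies in the discrete series at some finite prime corresponds to an elliptic curve over $K$, whose conductor is the level.
\end{lem}

Suppose that we are given a sequence of proper solutions of \eqref{eqp} with $p\to\infty$. For Theorem \ref{cases} it suffices to find a subsequence satisfying (a)--(c). We say that a property holds \emph{eventually} if it holds for all but finitely many terms. We may assume that $\gcd(y,2r)$ is constant. Since $|y|>1$, the ratio $u/v$ takes each value only finitely often, and so do the $j$-invariants of our curves. Hence Lemma \ref{quoted}(ii) applies eventually, and the levels it produces are bounded. Passing to a subsequence, we may assume that $E[p]$ and $E_{jk}[p]$ arise from fixed newforms $g$ and $g_{jk}$. The level of $g$ is supported at $2r$, and that of $g_{jk}$ at $2$.

\begin{lem}\label{limit}
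Fix a prime $\fl\nmid2r$ of $K$. Eventually $E$ has good reduction at $\fl$ and $a_\fl(E)=a_\fl(g)$. The same holds for $E_{jk}$ and $g_{jk}$. In particular, these newforms have rational eigenvalues, and a fixed prime $\ell\nmid2r$ eventually does not divide $y$.
\end{lem}
\begin{proof}
Modulo a prime above $p$, the eigenvalue $a_\fl(g)$ is congruent to $a_\fl(E)$ if the reduction is good, and to $\pm(N\fl+1)$ otherwise. These integers are bounded, so the congruence is eventually an equality. The bound $|a_\fl(g)|\leq2\sqrt{N\fl}$ of \cite{Bl} rules out the second possibility. The argument for $E_{jk}$ is identical. Finally, if $\ell\mid y$, then some prime above $\ell$ divides $vf_1$, and $E$ has bad reduction there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that \eqref{eq} has no proper solution when $n=p$ is a large prime. If $r\equiv13,37\pmod{40}$, then $2$ is a non-residue modulo $r$, so it has even order, and Lemma \ref{star} applies with $\ell=5$. Parts (b) and (c) of Theorem \ref{cases} then contradict each other. If $rr'\mid m$, then part (b) gives $r\mid y$, while Lemma \ref{limit} for the prime $r'$ gives $r\nmid y$.

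Thus in a proper solution with $n\geq2$ the exponent $n$ has a prime factor $p$ bounded in terms of $m$. As $\frac12+\frac1{2p}+\frac1r<1$, each of the corresponding equations \eqref{eqp} has finitely many proper solutions by \cite{DG}. So $x$, $y^n$ and $z$ are bounded, and $|y|>1$ bounds $n$.
\end{proof}

\begin{rem}
The proof works for any prime $r\geq5$ which satisfies $(*)$ and modulo which $2$ has even order. For a given $r$ one can also try $K'=K$. Take for example $r=19$, where $\Q(\zeta)$ has class number one, and $\ell=37$. The residues of $1/\tau$ at the nine primes above $37$ are the non-squares $5,13,14,17,18,19,22,23,31$. If $t^2-17$, $t^2-18$ and $t^2-19$ are non-zero squares, then $t^2\equiv7$ or $28$, and $t^2-5$ is a non-square. So Theorem \ref{main} also holds when $19\mid m$.
\end{rem}

\section{A fixed elliptic curve}
In this section we attach an elliptic curve to $g$ and prove parts (b) and (c) of Theorem \ref{cases}. We begin with a local computation.

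\begin{lem}\label{two}
Let $\fP\mid2$ be a prime of $K$, and let $W=W_{U,V}$ be an elliptic curve over $K_\fP$.
\begin{itemize}
\item[(i)] If $W$ has potentially multiplicative reduction, then $-\tau\eta$ is a square.
\item[(ii)] If $V$ is a unit and $2\mid U$, then $W$ has potentially good reduction, conductor exponent $5$, and $3\mid\ord\Delta$.
\item[(iii)] If $W$ has the three properties in \textup{(ii)}, then $\eta\equiv1\pmod4$.
\end{itemize}
\end{lem}
\begin{proof}
Since $K_\fP/\Q_2$ is unramified, $-1$ is not a square modulo $4$. So $\ord s\geq0$ implies $\ord\eta\in\{0,1\}$, while $\ord s<0$ implies $\ord\eta=2\ord s$. By \eqref{inv}, $j$ is integral if $\ord s\geq-1$, and $\ord j=12+4\ord s$ otherwise. In (i) we therefore have $\ord s\leq-4$, and
\begin{equation}\label{square}
-\tau\eta=(\tau s)^2\Bigl(1-\frac1{\tau s^2}\Bigr)
\end{equation}
is a square.

Now suppose that $s$ is integral and $\eta$ is a unit. After scaling we have $\ord V\in\{0,1\}$. If $V$ is a unit, then $\ord\Delta=6$, and the substitution $X\mapsto X+V$ gives $a_4\equiv2V^2$ and $a_6\equiv2UV^2\pmod4$. By Tate's algorithm the type is II, with conductor exponent $6$, if $U$ is a unit. It is III, with exponent $5$, if $2\mid U$. This proves (ii).

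If $\ord V=1$, write $(U,V)=(2U_1,2V_1)$. Then $W$ is $2$-isogenous to
$$
Y^2=X^3-2\tau U_1X^2-\tau(V_1^2-\tau U_1^2)X,
$$
which has $\ord\Delta=6$. Here $\xi=U_1+V_1$ is a unit, and $X\mapsto X+\xi$ gives $2\mid a_4$ and $a_6\equiv2\xi V_1^2\pmod4$. So the type is II and the exponent is $6$.

In (iii) we have $\ord s\geq-3$ and $3\mid\ord\eta$. If $\ord s=-3$, then $j$ is a unit, so $W$ is a quadratic twist of a curve with good reduction and has even conductor exponent. Hence $s$ is integral and $\eta$ is a unit. The computation above now gives $2\mid s$.
\end{proof}

\begin{lem}\label{curve}
The form $g$ corresponds to an elliptic curve $E_0/K$, and one of the following holds.
\begin{itemize}
\item[(I)] We have $r\mid y$, and for each inert $\fl$ eventually $\leg{-\tau f_1}{\fl}=1$.
\item[(II)] Up to isogeny $E_0=W_{U,V}$ with $U,V\in K$. The associated number $\eta=1-\tau s^2$ is a unit outside $2r$, and for each inert $\fl$ eventually
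\begin{equation}\label{symb}
\leg{f_1}{\fl}=\leg{\eta}{\fl}.
\end{equation}
At $\fr$ we have $\eta\equiv1$ if $r\nmid y$, and $-\tau\eta$ is a local square if $r\mid y$. At each $\fP\mid2$ we have $\eta\equiv1\pmod4$ if $y$ is odd, and $-\tau\eta$ is a local square if $y$ is even.
\end{itemize}
\end{lem}
\begin{proof}
We use the standard description of the inertia action on torsion points \cite{Se}. Let $\fP\mid2$. If $y$ is even, then $\ord_\fP j(E)=12-4\ord_2v$ is negative and prime to $p$. So inertia at $\fP$ acts on $E[p]$ through a group of order divisible by $p$. As $p\to\infty$, the form $g$ is special at $\fP$. If $y$ is odd, the level of $g$ has exponent $5$ at $\fP$ by Lemma \ref{two}(ii). An odd exponent excludes the principal series. In both cases Lemma \ref{quoted}(iii) provides $E_0$, and $E_0[p]\cong E[p]$.

We compare the inertia actions. If $y$ is even, $E_0$ has potentially multiplicative reduction at $\fP$. If $y$ is odd, $E_0$ has the three properties in Lemma \ref{two}(ii), because $3\mid\ord\Delta$ means that the image of inertia has order prime to $3$. If $r\mid y$, then
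$$
\ord_\fr j(E)=2-4d\ord_rv\equiv2r\pmod p,
$$
so $E_0$ has potentially multiplicative reduction at $\fr$. If $r\nmid y$, then $E$ has potentially good reduction at $\fr$ with $\ord_\fr\Delta=3$. In that case inertia at $\fr$ acts on $E_0[p]$ through a group of order $4$.

By Lemma \ref{limit} the traces $a_\fl(E_0)$ with $\fl\nmid2r$ are even. So $E_0$ has a point of order $2$ and a model $Y^2=X^3+aX^2+bX$. Put $b'=a^2-4b$. Over a finite field of odd order, the number of points on such a curve is $2$ modulo $4$ exactly when $b$ and $b'$ are both non-squares. For $E$ the two corresponding numbers are $\tau v^2$ and $-4\tau f_1$. Hence for each $\fl\nmid2r$ we eventually have
\begin{equation}\label{both}
\leg b\fl=\leg{b'}\fl=-1\quad\Longleftrightarrow\quad\leg\tau\fl=\leg{-\tau f_1}\fl=-1.
\end{equation}
On the left we use a model with good reduction at $\fl$.

By Chebotarev's theorem, the kernels of the quadratic characters attached to $b$ and $b'$ cover the absolute Galois group of $L$. A group is not the union of two proper subgroups, so $b$ or $b'$ is a square in $L$. Passing to the $2$-isogenous curve interchanges their square classes. We may therefore assume that $b$ or $b/\tau$ is a square in $K$.

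Suppose that $b$ is a square. Then the $2$-isogenous curve has square discriminant, so inertia at $\fr$ cannot act through a group of order $4$. Thus $r\mid y$, and \eqref{both} gives (I).

Otherwise $E_0=W_{U,V}$ and $b'=-4\tau V^2\eta$. By \eqref{inv}, $j(E_0)$ is integral at an odd prime if and only if $\eta$ is a unit there. So $\eta$ is a unit outside $2r$, and \eqref{both} gives \eqref{symb}. If $s\neq0$, then $\ord_\fr(\tau s^2)$ is odd. It is positive when $r\nmid y$ and negative when $r\mid y$. Together with \eqref{square} this proves the statement at $\fr$. The statement at $\fP$ follows from Lemma \ref{two}.
\end{proof}

We call $\delta\in K^\times$ \emph{unramified} if $K(\sqrt\delta)/K$ is unramified at all finite primes. The norm of an unramified number to a subfield $K'$ is unramified, because its id\`ele class character is the restriction of that of $\delta$. So this norm is a square if $K'$ has odd narrow class number. Recall also that $K(\sqrt{-\tau})/K$ is unramified at $2$. In case (II) it follows that $\eta$ is unramified if $r\nmid y$, and that $-\tau\eta$ is unramified if $r\mid y$.

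\begin{proof}[Proof of Theorem \ref{cases}\textup{(c)}]
Assume $(*)$ and $r\mid y$. Put $\delta=1$ in case (I) and $\delta=-\tau\eta$ in case (II). Then $N_{K/K'}\delta$ is a square. Eventually $\ell\nmid y$; choose $t\equiv u/v\pmod\ell$. For $\fl\mid\ell$ we have $t^2-1/\tau\equiv-\tau f_1/(\tau v)^2\pmod\fl$. By Lemma \ref{curve} this number eventually has the same quadratic character as $\delta$ at every $\fl\mid\ell$. Hence $N_{K/K'}(t^2-1/\tau)$ is a non-zero square modulo all primes above $\ell$, contrary to $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cases}\textup{(b)}, assuming \textup{(a)}]
Suppose that $r\nmid y$. Then $y$ is even and we are in case (II). Let $K'$ and $M$ be the largest subfields of $2$-power degree in $K$ and $\Q(\zeta)$. Since $[K:K']$ is odd, $M$ is generated over $K'$ by the square root of $N_{K/K'}(-\tau)$. The field $K'$ is a cyclic $2$-extension of $\Q$ with at most one ramified prime, so its narrow class number is odd by genus theory. Thus $N_{K/K'}\eta$ is a square.

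As $-\tau\eta$ is a square at all primes above $2$, so is $N_{K/K'}(-\tau)$. These primes therefore split in $M/K'$. But $M/\Q$ is cyclic of $2$-power degree, so $2$ splits completely in $M$. This means that $2$ has odd order modulo $r$.
\end{proof}

\section{Cartan subgroups}
The notation of this section is independent of the other sections. We normalize the absolute value on $\overline\Q_\ell$ by $|\ell|=1/\ell$.

\begin{thm}\label{cartan}
For every $d\geq1$ there is a number $p_1(d)$ with the following property. Let $W$ be an elliptic curve over a number field $F$ of degree $d$, let $P\in W(F)$ have order $2$, and let $\ell>4d$ be a prime. Suppose that the $d$ embeddings $F\to\overline\Q_\ell$ turn $(W,P)$ into Tate curves $(\overline\Q_\ell^\times/q_i^\Z,-1)$, where
$$
|q_i+q_k|=|q_i|<1\qquad(1\leq i,k\leq d).
$$
Then for no prime $p>p_1(d)$ does the image of $\operatorname{Gal}(\overline F/F)$ in $\operatorname{Aut}W[p]$ lie in the normalizer of a Cartan subgroup.
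\end{thm}

Note that $p_1(d)$ does not depend on $\ell$, and that $p=\ell$ is allowed. We identify $\mathbb C$ with $\overline\Q_\ell$, and write $R$ for the valuation ring and $\F$ for the residue field.

Let $X$ be $X_0(p)$, or the curve which combines the level structures of $X_0(2)$ and $X_{\rm ns}^+(p)$. In the second case the Jacobian of $X$ is isogenous over $\Q$ to a factor of $J_0(2p^2)$, compatibly with the Hecke operators; see \cite{ChJ} and \cite{DM}. The space $S$ of cusp forms of weight $2$ on $X$ is a sum of eigenspaces for the $T_k$ with $\gcd(k,2p)=1$, and each eigenspace belongs to a classical newform $\phi$. Write $S=S^0\oplus S^1$, where $S^0$ collects the eigenspaces with $L(\phi,1)\neq0$ and $S^1$ the others. By \cite{KL} and \cite[Corollary 14.3]{Kato}, $S^0$ is the cotangent space of a quotient of the Jacobian with finitely many rational points.

\begin{lem}\label{log}
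Let $\sum x_i$ be a divisor on $X$ defined over $\Q$. Suppose that $x_i$ has canonical parameter $t_i$ at a cusp $c_i$, with $|t_i|<1$. Let $f\in S^0$, and let $\sum_{m\geq1}a_{m,i}t^m\,dt/t$ be the expansion of its differential at $c_i$. Then
$$
\sum_i\sum_{m\geq1}a_{m,i}\frac{t_i^m}{m}=0.
$$
\end{lem}
\begin{proof}
By the Manin--Drinfeld theorem, a multiple of the class of $\sum(x_i-c_i)$ is rational. Its image in the above quotient is therefore torsion. The displayed sum is the $\ell$-adic logarithm of this image, evaluated on $f$.
\end{proof}

For $p\neq\ell$ put $\psi(a)=e^{2\pi ia/p}$ for $a\in\F_p$. We use the same letter for its reduction to $\F$. Fix a non-square $\varepsilon\in\F_p$. We identify $(A,B,C)\in\F_p^3$ with the form $Q=AX^2+BXY+CY^2$, and put
$$
\Omega=\{Q\in\F_p^3:\ \disc Q=\varepsilon\}.
$$

\begin{lem}\label{sphere}
Let $\ell\neq2,p$. If $p$ is large in terms of $k$ only, then any $k$ distinct characters $\F_p^3\to\F^\times$ are linearly independent as functions on $\Omega$.
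\end{lem}
\begin{proof}
Let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle Q,Q\rangle=\disc Q$, and put $\mathcal K(Z)=\sum_{Q\in\Omega}\psi(\langle Z,Q\rangle)$. Suppose that $D=\disc Z\neq0$, and write $Q=sZ+Q'$ with $Q'\perp Z$. On the plane $Z^\perp$ the discriminant takes all non-zero values equally often, and takes the value $0$ exactly $p$ times more or less often. Hence
$$
\mathcal K(Z)=\pm p\sum_{s^2D=\varepsilon}\psi(sD).
$$
This vanishes if $D$ is a square. Otherwise it has the form $\pm p(\psi(a)+\psi(-a))$, which is non-zero in $\F$.

Suppose that $\sum_j\lambda_j\psi(\langle Z_j,Q\rangle)=0$ on $\Omega$, with distinct $Z_1,\ldots,Z_k$. Then $\sum_j\lambda_j\mathcal K(Z+Z_j)=0$ for all $Z$. The polynomials $\disc(Z+Z_j)$ are absolutely irreducible and define cones with distinct vertices. So the variety
$$
w_1^2=\varepsilon\disc(Z+Z_1)\neq0,\qquad w_j^2=\disc(Z+Z_j)\neq0\quad(2\leq j\leq k)
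$$
is geometrically irreducible. By the Lang--Weil estimate it has a point over $\F_p$ when $p$ is large in terms of $k$. This point gives $\lambda_1=0$, and the other $\lambda_j$ vanish for the same reason.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cartan}]
In this proof the words ``large'' and ``bounded'' refer to $d$ only. Assume that $p$ is large and that the image lies in the normalizer of a Cartan subgroup. All $|q_i|$ are equal. Let $\pi$ be a $p$th root of $q_1$. The image has order prime to $p$, so $p$ divides the valuation of $q_1$ in the corresponding completion of $F$. Hence $|\pi|\leq\ell^{-1/d}$. If $\ell^a\mid m$ with $a\geq1$, then $m\geq a\ell\geq2d+1+ad$. It follows that
\begin{equation}\label{tail}
|\pi^m/m|\leq|\pi|^{2d+1}\qquad\text{for all }m>2d.
\end{equation}

\emph{The split case.} The $d$ conjugates of $W$, each with its two distinguished subgroups of order $p$, give a rational divisor of degree $2d$ on $X_0(p)$. If a subgroup is $\mu_p$, the point has parameter $q_i$ at $\infty$. Otherwise the subgroup is generated by a $p$th root $t$ of $q_i$, and the image of the point under $w_p$ has parameter $t$ at $\infty$. The second possibility occurs at least once. Since $w_p=-1$ on $S^0$, Lemma \ref{log} gives
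$$
\sum_m\lambda_ma_m(f)=0\quad(f\in S^0),\qquad\lambda_m=\frac1m\Bigl(\sum q_i^m-\sum t^m\Bigr),
$$
where the two inner sums run over the points of the two kinds.

By Newton's identities over $\F$, we have $|\lambda_m|=|\pi|^m$ for some $m\leq2d$. The operator $T=\sum\lambda_mT_m$ annihilates $S^0$. The real integral cycle $e=(T_2-3)\{0,\infty\}$ is orthogonal to $S^1$, so $Te=0$. Divide by the largest $\lambda_m$ and reduce to $\F$. By \eqref{tail} only terms with $m\leq2d$ remain. We obtain a non-trivial relation between the $T_m\{0,\infty\}$, $m\leq4d$, in the homology of $X_0(p)$ relative to the cusps. But for large $p$ these symbols are linearly independent over every field, by Parent \cite[Proposition 1.9]{Pa}. This is a contradiction.

\emph{The non-split case.} Here $p\neq\ell$. Otherwise inertia would contain an element with eigenvalues in $\F_p$ whose ratio has order at least $(p-1)/d>2$, and the normalizer has no such element. We proceed in four steps.

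\emph{Step 1: Fourier expansions.} Let $\Gamma=\Gamma_0(2)$ and let $\mathbb H$ be the upper half plane. The curve $X$ is the compactified quotient of $\mathbb H\times(\Omega/\pm1)$ under $\gamma(w,Q)=(\gamma w,Q\circ\gamma^{-1})$. An element $f\in S$ is a family $(f_Q)_{Q\in\Omega}$ of cusp forms for $\Gamma(2p)$ such that $f_{-Q}=f_Q$ and $f_Q|\gamma=f_{Q\circ\gamma}$ for $\gamma\in\Gamma$. We have $AC\neq0$ on $\Omega$, and $\gamma_\infty=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ sends $(A,B)$ to $(A,B+2A)$. So we can write
$$
f_Q=\sum_{m\geq1}\psi\Bigl(\frac{mB}{2A}\Bigr)a_m(f,A)\,t^m,\qquad t=\exp(2\pi iw/p),
$$
with $a_m(f,-A)=a_m(f,A)$. (Inside exponentials, $\pi$ has its usual meaning.)

For $p\nmid m$ the commuting Hecke operators are given by
$$
(T_mf)_Q=\sum_hf_{Q*h^{-1}}|h,\qquad Q*h=(\det h)^{-1}Q\circ h,
$$
where $h=\left(\begin{smallmatrix}a&b\\0&e\end{smallmatrix}\right)$ with $ae=m$, $a$ odd and $0\leq b<e$. They preserve $S^0$ and $S^1$, and $a_1(T_mf,A)=a_m(f,mA)$. For $c\in\F_p^\times$ and $p\nmid m$ put
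$$
a_{m,c}(f)=a_m\Bigl(f,\frac m{2c}\Bigr)=a_{1,c}(T_mf).
$$
Summing first over $B$, we find
\begin{equation}\label{gc}
g_c(f):=\frac1p\sum_{Q\in\Omega}\psi(cB)f_Q=\sum_{p\nmid k}a_{1,c}(T_kf)\,t^k.
\end{equation}
The function $g_c(f)(pw)$ is a cusp form for $\Gamma_0(2p^2)$. By \eqref{gc}, $g_c$ commutes with the $T_k$ for $\gcd(k,2p)=1$. Hence
\begin{equation}\label{S1}
\int_0^{i\infty}g_c(f)\,dw=0\qquad\text{for }f\in S^1.
\end{equation}

Let $S_R$ be the lattice of all $f\in S$ with coefficients in $R$. We claim that the $a_{m,c}$ generate its dual. By Nakayama's lemma it is enough to show that $f\in S_R$ reduces to zero whenever all $a_{m,c}(f)$ do. By the $q$-expansion principle, the reductions $\bar f_Q$ are regular differentials on $X(2p)$ over $\F$. The assumption gives $\bar f_{Q\circ\gamma_\infty}=\bar f_Q$ for all $Q$. Applying elements of $\Gamma$, we get the same for all $\Gamma$-conjugates of $\gamma_\infty$. These generate $\mathrm{SL}_2(\F_p)$, which is transitive on $\Omega$. So $\bar f_Q$ is independent of $Q$ and is $\Gamma$-invariant. The covering $X(2p)\to X_0(2)$ is tame, so $\bar f_Q$ descends to a regular differential on a curve of genus $0$. This proves the claim.

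\emph{Step 2: a relation between coefficients.} The conjugates of $(W,P)$ give a rational divisor of degree $d$ on $X$. Since $P$ becomes $-1$, its points lie near cusps above the cusp $\infty$ of $X_0(2)$. By Lemma \ref{log}, there are $A_i\in\F_p^\times$ and $p$th roots $t_i$ of $q_i$ such that
$$
\Lambda(f)=\sum_{i=1}^d\sum_{m\geq1}a_m(f,A_i)\frac{t_i^m}m
$$
vanishes on $S^0$. By \eqref{tail} and the claim, $\Lambda$ is a finite sum $\sum\lambda_{m,c}a_{m,c}$ over $p\nmid m$ and $c\in\F_p^\times$, where $\lambda_{m,-c}=\lambda_{m,c}$ and
\begin{equation}\label{lam}
\lambda_{m,c}\equiv\frac1{2m}\sum_{i:\ 2cA_i=\pm m}t_i^m\pmod{\pi^{2d+1}R}.
\end{equation}
By \eqref{gc} we have $\sum\lambda_{m,c}\,g_c(T_mf)=\sum_{p\nmid k}\Lambda(T_kf)t^k$, which is zero for $f\in S^0$. Together with \eqref{S1} this gives
$$
\sum_{m,c}\lambda_{m,c}\int_0^{i\infty}g_c(T_mf)\,dw=0\qquad\text{for all }f\in S.
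$$
The middle coefficient of $Q*h$ is $B+2Ab/e$. So the last relation reads
\begin{equation}\label{chain}
\sum_{\kappa\in\Q\cap[0,1)}\ \sum_{Q\in\Omega}\ \sum_c\mu_{n(\kappa),c}\,\psi\bigl(c(B+2\kappa A)\bigr)\int_\kappa^{i\infty}f_Q\,dw=0.
\end{equation}
Here $n(\kappa)$ is the denominator of $\kappa$, and only denominators prime to $p$ occur. The coefficient $\mu_{n,c}=\mu_{n,-c}$ is $\lambda_{n,c}$ plus an integral combination of $\lambda_{2n,c},\lambda_{3n,c},\ldots$.

Consider the residues in $\F^\times$ of the numbers $t_i/\pi$ with $A_i=\pm A_1$. By the hypothesis on the $q_i$, no two of them have sum zero. So distinct residues have distinct squares, and their multiplicities are less than $\ell$. By Vandermonde's determinant, the sum of their $n$th powers is non-zero for some odd $n<2d$. For $c=n/(2A_1)$, \eqref{lam} then gives $|\mu_{n,c}|=|\pi|^n$.

Divide all $\mu_{n,c}$ by one of largest absolute value among those with $n$ odd. For odd $n$ they now lie in $R$, and their reductions $\bar\mu_{n,c}$ are not all zero. By \eqref{tail} and \eqref{lam}, $\bar\mu_{n,c}=0$ unless $n\leq2d$ and $c$ lies in
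$$
\mathcal C=\{\pm m/(2A_i):\ 1\leq m\leq2d,\ 1\leq i\leq d\}.
$$

\emph{Step 3: a cycle homologous to zero.} The left-hand side of \eqref{chain} is the integral of $f$ over a $1$-chain $\sigma$ on $X$. Represent cusps by primitive vectors $\alpha,\beta\in\Z^2$. Put $n=|\det(\alpha,\beta)|$, $Q(\alpha,\beta)=Q(\alpha+\beta)-Q(\alpha)-Q(\beta)$ and
$$
\varphi_{\alpha\beta}(Q)=\sum_c\mu_{n,c}\,\psi\bigl(c\,Q(\alpha,\beta)/n\bigr),
$$
with $\varphi_{\alpha\beta}=0$ if $p\mid n$. For the pair $(\kappa,\infty)$ this is the coefficient in \eqref{chain}. Up to a factor $2$, the lift of $\sigma$ to $\mathbb H\times\{Q\}$ is therefore the sum of the weighted geodesics $\varphi_{\alpha\beta}(Q)\{\alpha,\beta\}$ over all ordered pairs with $\beta\in\Gamma\infty$. Since $\varphi_{\alpha\beta}=\varphi_{\beta\alpha}$, the pairs with $\alpha\in\Gamma\infty$ cancel. The remaining pairs have $\alpha\in\Gamma0$ and $n$ odd. So $\sigma$ has coefficients in $R$.

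When $Q$ runs through an orbit of the stabilizer of $\alpha$ or of $\beta$ in $\Gamma$, the number $Q(\alpha,\beta)$ runs through $\F_p$, because $Q(\alpha)Q(\beta)\neq0$. So $\varphi_{\alpha\beta}$ has sum zero on such an orbit, and $\sigma$ is a cycle. It is fixed by the antiholomorphic involution $(w,A,B,C)\mapsto(-\bar w,A,-B,C)$ of $X$. By \eqref{chain} it is thus orthogonal to both the holomorphic and the antiholomorphic differentials. Hence its class in $H_1(X,R)$ is zero.

The reduction of $\sigma$ is consequently the boundary of a $2$-chain with coefficients in $\F$. Lifting this $2$-chain gives an $\F$-valued function $\nu(w,Q)$ with
$$
\nu(\gamma w,Q)=\nu(w,Q\circ\gamma)\qquad(\gamma\in\Gamma).
$$
It is locally constant off the geodesics $\{\alpha,\beta\}$ with $\alpha\in\Gamma0$, $\beta\in\Gamma\infty$ and $n\leq2d$. We normalize it so that it increases by $\bar\varphi_{\alpha\beta}(Q)$ when such a geodesic is crossed from its left to its right.

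\emph{Step 4: the contradiction.} The non-vertical geodesics among these have diameter at most $2d$. So only vertical ones come near $\infty$, and likewise only those ending at $0$ meet a small horoball at $0$. Let $\nu_\infty(Q)$ and $\nu_0(Q)$ be the values of $\nu$ just to the right of the imaginary axis, near $\infty$ and near $0$.

Moving from $w$ to $w+1$ near $\infty$ shows that $\nu_\infty(Q\circ\gamma_\infty)-\nu_\infty(Q)=\sum_\kappa\bar\varphi_{\kappa\infty}(Q)$. From now on $\kappa$ runs over the fractions in $(0,1]$ with odd denominator at most $2d$. It follows that, up to a function of $A$ alone, $\nu_\infty$ equals
$$
G(A,B)=\sum_\kappa\sum_{c\in\mathcal C}\bar\mu_{n(\kappa),c}\frac{\psi(c(B+2\kappa A))}{\psi(2cA)-1}.
$$
A generator of the stabilizer of $0$ sends $(B,C)$ to $(B+4C,C)$. So, up to a function of $C$ alone, $\nu_0$ equals a linear combination $G_0(B,C)$ of a bounded number of terms $\psi(cB+c'C)/(\psi(4cC)-1)$ with $c\in\mathcal C$.

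The geodesics which cross the imaginary axis have endpoints different from $0$ and $\infty$, with bounded numerators and denominators. Hence $\nu_\infty-\nu_0$ is a linear combination $H(A,B,C)$ of a bounded number of characters of $\F_p^3$, each of them non-trivial in $C$.

For a function $\Phi$ write $\Phi^-=\Phi(A,B,C)-\Phi(A,-B,C)$. We have shown that
\begin{equation}\label{minus}
G^-(A,B)-G_0^-(B,C)=H^-(A,B,C)
\end{equation}
on $\Omega$. Multiplying by $\prod_{c\in\mathcal C}(\psi(2cA)-1)(\psi(4cC)-1)$ turns \eqref{minus} into a relation between a bounded number of characters. By Lemma \ref{sphere}, \eqref{minus} therefore holds for all $(A,B,C)\in\F_p^3$ with $AC\neq0$. Thus
$$
G^-(A,B)-G^-(1,B)=H^-(A,B,C)-H^-(1,B,C).
$$
Fewer than $p$ distinct characters of $\F_p$ are linearly independent on $\F_p^\times$, again by Vandermonde's determinant. Applying this in the variable $C$, we see that $G^-$ does not depend on $A$.

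Take the coefficient of $\psi(cB)$ in $G^-$. We find a constant $k_c$ such that, for all $A\neq0$,
$$
\sum_\kappa\bar\mu_{n(\kappa),c}\bigl(\psi(2c\kappa A)+\psi(2c(1-\kappa)A)\bigr)=k_c\bigl(\psi(2cA)-1\bigr).
$$
For large $p$, the fractions in $[0,1]$ with denominator at most $2d$ are distinct modulo $p$. Comparing coefficients gives $2\bar\mu_{n,c}=0$ for odd $n>1$, and $\bar\mu_{1,c}=k_c=-k_c$. So all $\bar\mu_{n,c}$ with $n$ odd vanish, contrary to Step 2.
\end{proof}

\section{The case $\gcd(y,2r)=1$}
We return to the sequence of solutions of Sections 2 and 3, and assume that $\gcd(y,2r)=1$. Then case (II) of Lemma \ref{curve} holds, and $\eta=1-\tau s^2$ is a unit of $K$ with $\eta\equiv1\pmod4$. We shall show that $\eta=1$ by determining the signs of its conjugates.

\begin{lem}\label{order}
There is an integer $J$ with $0\leq J\leq d$ such that $\eta_j>0$ for $1\leq j\leq J$ and $\eta_j<0$ for $J<j\leq d$.
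\end{lem}
\begin{proof}
Suppose that $1\leq j<k\leq d$ and $\eta_j<0<\eta_k$. The $2$-adic Galois representation of $g_{jk}$ is odd and is unramified at the finite primes not dividing $2$. Let $F$ be the field cut out by its reduction modulo $8$, enlarged by the $8$th roots of unity and the square roots of all units of $K$. Then $F/K$ is unramified at $\fr$, so $F\cap L=K$. By Chebotarev's theorem there is an inert prime $\fl$ whose Frobenius class in $F/K$ is that of complex conjugation. Thus
$$
N\fl\equiv-1,\qquad a_\fl(g_{jk})\equiv0\pmod8,
$$
and $\leg\xi\fl$ is the sign of $\xi$ for every unit $\xi$ of $K$.

By Lemma \ref{limit}, the number of points of $E_{jk}$ modulo $\fl$ is eventually divisible by $8$. One of the three points of order $2$ is then a double. In the notation \eqref{ABC}, one of the pairs $(-A,B)$, $(A,-C)$, $(-B,C)$ therefore consists of squares modulo $\fl$.

On the other hand, \eqref{symb} applied to the conjugates of $\fl$ gives $\leg{f_j}\fl=-1$ and $\leg{f_k}\fl=1$ eventually. The units $\tau_j/\tau$ and $\tau_k/\tau$ are positive, and the unit $(\tau_j-\tau_k)/(4\tau)$ is negative. So $A$, $B$ and $C$ are all non-squares, a contradiction.
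\end{proof}

\begin{lem}\label{CM}
We have $\eta=1$, and so $j(E_0)=1728$.
\end{lem}
\begin{proof}
The conjugates of $\eta$ are unramified, so their Hilbert symbols with a unit are trivial at all finite primes. By the product formula, a conjugate of $\eta$ and a unit are simultaneously negative at an even number of real places.

If $k$ is a non-residue modulo $r$, the unit $(\zeta^k-\zeta^{-k})/(\zeta-\zeta^{-1})$ is congruent to $k$ modulo $\fr$, so its norm is $-1$. This excludes $J=0$.

Next we use the unit $-(1+\theta_1)$. For $1\leq j\leq d$, its $j$th conjugate is negative exactly when $j<r/3$. Let $b$ be a power of $2$, and pair this unit with $\eta_b$. Put
$$
Z=\bigcup_{c\in\Z}[cr+J+1,\ cr+r-J-1].
$$
By Lemma \ref{order}, the number $N_b$ of multiples of $b$ in $Z\cap(0,br/3)$ is even.

Suppose that $r/3<J<d$. Each block of $Z$ contains $2(d-J)$ integers and lies in $(cr+r/3,\,cr+2r/3)$. Let $b$ be the largest power of $2$ dividing $2(d-J)$. The interval $(0,br/3)$ contains $(b\pm1)/3$ whole blocks and meets no other block. This number is odd, and each block contains an odd number of multiples of $b$. So $N_b$ is odd, a contradiction.

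Suppose that $0<J<r/3$. Let $J'$ be the even number among $J$ and $J+1$, and let $b$ be the largest power of $2$ dividing $J'$. The integers of $(0,br/3)$ outside $Z$ are those of $[1,J]$ and of the intervals $[cr-J,cr+J]$ with $0<c<b/3$. Since $b\nmid cr\pm J'$, each of the latter intervals contains $2J'/b$ multiples of $b$, an even number. Hence
$$
N_b\equiv\lfloor r/3\rfloor-\lfloor J/b\rfloor\pmod2,\qquad N_1=\lfloor r/3\rfloor-J.
$$
But $J$ and $\lfloor J/b\rfloor$ have opposite parity, so $N_1$ and $N_b$ cannot both be even.

We conclude that $J=d$. Then $0<\eta_j=1-\tau_js_j^2\leq1$ for all $j$, and the product of the $\eta_j$ is $1$. So $\eta=1$, and \eqref{inv} gives $j(E_0)=1728$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cases}\textup{(a)}]
Suppose that $\gcd(y,2r)=1$ along our sequence. By Lemma \ref{CM}, $E_0$ has complex multiplication by $\Z[i]$. So the Galois image on $E[p]\cong E_0[p]$ lies in the normalizer of a Cartan subgroup. The same holds for $W=E/\langle(0,0)\rangle$, whose invariant is
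$$
j(W)=\frac{64(\tau u^2+3v^2)^3}{v^2f_1^2}.
$$
Let $P$ generate the kernel of the dual isogeny $W\to E$.

Suppose that $v$ has a prime factor $\ell$. Then $\ell\mid y$, so $\ell\nmid2r$. By Lemma \ref{limit}, eventually $\ell>4d$ and $\ell$ divides none of the non-zero integers $N_{K/\Q}(\tau_j+\tau_k)$. Over $\overline\Q_\ell$ the conjugates of $W$ are Tate curves with parameters
$$
q_j=\frac{v^2}{64\tau_ju^2}(1+\epsilon_j),\qquad|\epsilon_j|<1.
$$
Hence $|q_j+q_k|=|q_j|$ for all $j,k$. Moreover $|j(E)|=|v|^{-4}=|j(W)|^2$ under every embedding, so $P$ corresponds to $-1$ on each Tate curve. For $p>p_1(d)$ this contradicts Theorem \ref{cartan}.

Thus eventually $v=\pm1$, and \eqref{fac} gives
$$
(\pm y)^p=\prod_{j=1}^d(1-\tau_ju^2),\qquad|y|>1.
$$
The right-hand side is a fixed polynomial in $u$ with integer coefficients and at least two distinct zeros. By the theorem of Schinzel and Tijdeman \cite{ST}, the exponent $p$ is bounded. This contradiction proves (a), and completes the proofs of Theorems \ref{cases} and \ref{main}.
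\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S. Anni and S. Siksek, Modular elliptic curves over real abelian fields and the generalized Fermat equation $x^{2\ell}+y^{2m}=z^p$, \emph{Algebra Number Theory} 10 (2016), 1147--1172.
\bibitem{BC} M. A. Bennett and I. Chen, Multi-Frey $\Q$-curves and the Diophantine equation $a^2+b^6=c^n$, \emph{Algebra Number Theory} 6 (2012), 707--730.
\bibitem{BCDY} M. A. Bennett, I. Chen, S. R. Dahmen and S. Yazdani, Generalized Fermat equations: a miscellany, \emph{Int. J. Number Theory} 11 (2015), 1--28.
\bibitem{BEN} M. A. Bennett, J. S. Ellenberg and N. C. Ng, The Diophantine equation $A^4+2^\delta B^2=C^n$, \emph{Int. J. Number Theory} 6 (2010), 311--338.
\bibitem{BP} A. B\'erczes and I. Pink, On the Diophantine equation $x^2+p^{2k}=y^n$, \emph{Arch. Math.} 91 (2008), 505--517.
\bibitem{BCDF} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, Legendre descent for generalized Fermat equations, arXiv:2612.35775.
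\bibitem{Bl} D. Blasius, Hilbert modular forms and the Ramanujan conjecture, in \emph{Noncommutative geometry and number theory}, Vieweg, 2006, 35--56.
\bibitem{ChJ} I. Chen, The Jacobians of non-split Cartan modular curves, \emph{Proc. London Math. Soc.} 77 (1998), 1--38.
\bibitem{Ch5} I. Chen, On the equation $a^2+b^{2p}=c^5$, \emph{Acta Arith.} 143 (2010), 345--375.
\bibitem{Da} S. R. Dahmen, A refined modular approach to the Diophantine equation $x^2+y^{2n}=z^3$, \emph{Int. J. Number Theory} 7 (2011), 1303--1316.
\bibitem{DG} H. Darmon and A. Granville, On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$, \emph{Bull. London Math. Soc.} 27 (1995), 513--543.
\bibitem{DM} H. Darmon and L. Merel, Winding quotients and some variants of Fermat's Last Theorem, \emph{J. Reine Angew. Math.} 490 (1997), 81--100.
\bibitem{Fr} N. Freitas, On Fermat-type equations of signature $(r,r,p)$, arXiv:2609.32509.
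\bibitem{FLS} N. Freitas, B. V. Le Hung and S. Siksek, Elliptic curves over real quadratic fields are modular, \emph{Invent. Math.} 201 (2015), 159--206.
\bibitem{FS} N. Freitas and S. Siksek, The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields, \emph{Compos. Math.} 151 (2015), 1395--1415.
\bibitem{Kam} S. Kamienny, Torsion points on elliptic curves and $q$-coefficients of modular forms, \emph{Invent. Math.} 109 (1992), 221--229.
\bibitem{Kato} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, \emph{Ast\'erisque} 295 (2004), 117--290.
\bibitem{KL} V. A. Kolyvagin and D. Yu. Logachev, Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties, \emph{Leningrad Math. J.} 1 (1990), 1229--1253.
\bibitem{Le} M. Le, On the Diophantine equation $x^2+p^2=y^n$, \emph{Publ. Math. Debrecen} 63 (2003), 67--78.
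\bibitem{Leb} V. A. Lebesgue, Sur l'impossibilit\'e, en nombres entiers, de l'\'equation $x^m=y^2+1$, \emph{Nouv. Ann. Math.} 9 (1850), 178--181.
\bibitem{Me} L. Merel, Bornes pour la torsion des courbes elliptiques sur les corps de nombres, \emph{Invent. Math.} 124 (1996), 437--449.
\bibitem{MJ} P. Michaud-Jacobs, On some generalized Fermat equations of the form $x^2+y^{2n}=z^p$, arXiv:2107.03908.
\bibitem{Mo} F. Momose, Rational points on the modular curves $X_{\rm split}(p)$, \emph{Compositio Math.} 52 (1984), 115--137.
\bibitem{NT} F. Najman and G. C. Turcas, Irreducibility of mod $p$ Galois representations of elliptic curves with multiplicative reduction over number fields, arXiv:2004.07611.
\bibitem{Pa} P. Parent, Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres, \emph{J. Reine Angew. Math.} 506 (1999), 85--116.
\bibitem{ST} A. Schinzel and R. Tijdeman, On the equation $y^m=P(x)$, \emph{Acta Arith.} 31 (1976), 199--204.
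\bibitem{Se} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, \emph{Invent. Math.} 15 (1972), 259--331.
\bibitem{Te} Sz. Tengely, On the Diophantine equation $x^2+q^{2m}=2y^p$, \emph{Acta Arith.} 127 (2007), 71--86.
\bibitem{Ter} G. Terjanian, Sur l'\'equation $x^{2p}+y^{2p}=z^{2p}$, \emph{C. R. Acad. Sci. Paris} 285 (1977), 973--975.
\end{thebibliography}

\end{document}
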